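\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}

\title{Zero-Variance Sequential Importance Sampling of\\
Binary Contingency Tables in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sequential importance sampling (SIS) builds a $0/1$ table with prescribed margins one line at a time. The standard version can be wrong by an exponential factor, and its known guarantees require very sparse margins. We show that the ideal version, whose output is exactly uniform and whose weights have variance zero, can be run in expected time $N^{1+o(1)}$, where $N$ is the number of ones. This holds whenever the product of the largest row sum and the largest column sum is at most a small constant times $N$. It also holds for dense, nearly regular margins of bounded aspect ratio. For the same inputs we approximate the number of tables within $1\pm\eps$ \emph{deterministically}, in time $N^{1+o(1)}\eps^{-o(1)}$. The results extend to simple graphs with prescribed degrees. In particular, for every $d$, an exactly uniform $d$-regular graph on $n$ vertices can be generated in expected time $(nd)^{1+o(1)}$. Previous fast exact generators required $d=o(\sqrt n)$.
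\end{abstract}

\section{Introduction}

Let $\Omega$ be the set of $m\times n$ tables with entries in $\{0,1\}$ and with given row and column sums, and let $N$ be the number of ones in such a table. Exact conditional tests in statistics call for uniform samples from $\Omega$ and for estimates of $|\Omega|$. The SIS method of Chen, Diaconis, Holmes and Liu~\cite{CDHL} addresses both tasks. It fills in a table $T$ line by line from a convenient proposal distribution, records the probability $\mu(T)$ of the result, and averages the weights $1/\mu(T)$.

Bez\'akov\'a, Sinclair, \v{S}tefankovi\v{c} and Vigoda~\cite{BSSV} found margins on which this average appears to settle while being exponentially too small. They also observed good behavior on regular margins. They asked for conditions under which SIS works, both for tables and for graphs with prescribed degrees~\cite{BD}. The positive results of Blanchet~\cite{Bla} and of Bayati, Kim and Saberi~\cite{BKS} apply when all sums are below roughly $N^{1/4}$, and to regular graphs of degree below roughly $\sqrt n$.

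There is always one proposal that cannot fail: choose each next piece with probability proportional to its number of completions. Then $\mu(T)=1/|\Omega|$ for every $T$. This proposal is usually regarded as out of reach, because it seems to require exact counting. We show that on two large classes of inputs it can be carried out exactly, at almost no extra cost. This has two benefits.
\begin{description}
\item[Speed:] One trial takes time almost linear in the size of its output, and the output is exactly uniform.
\item[Certified accuracy:] The common weight $|\Omega|$ is computed deterministically to any prescribed accuracy. No stopping rule is needed.
\end{description}

We treat tables and graphs together. Let the \emph{host} $H$ be $K_{m,n}$ (tables) or $K_n$ (graphs). Write $\nu$ for its number of vertices, $E$ for its edge set, and $h_v$ for the degree of $v$ in $H$. For a degree sequence $\dd$, let $Z(\dd)$ be the number of spanning subgraphs of $H$ with these degrees. Each has $N$ edges, and $\lambda=N/|E|$ is the \emph{density}. For tables, $\Delta_r$ and $\Delta_c$ denote the largest row sum and the largest column sum. For graphs, both denote the largest degree. We assume that $Z(\dd)>0$ and that the input has no zero degrees.

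Call $\dd$ \emph{$(A,K)$-balanced} if
\[
1/A\le\lambda\le 1-1/A,\qquad |d_v-\lambda h_v|\le\sqrt{K\nu}\quad\text{for all }v,
\]
and, for tables, each side of $H$ has at least $\nu/A$ vertices.

\begin{theorem}\label{thm:main}
There is an absolute constant $\eta>0$ with the following property. Fix $A\ge2$, and suppose that either
\begin{enumerate}[(i)]
\item $\Delta_r\Delta_c\le\eta N$, or
\item $\dd$ is $(A,A\log\nu)$-balanced.
\end{enumerate}
Then, for tables and for graphs:
\begin{enumerate}[(a)]
\item for any $\eps\in(0,1/2)$, a deterministic algorithm computes $\log Z(\dd)$ within $\pm\eps$ in time $N\exp(O(\log^{3/4}(N/\eps)))$;
\item a sequential algorithm using fair random bits outputs an exactly uniform realization of $\dd$ in expected time $N\exp(O(\log^{3/4}N))$.
\end{enumerate}
In case (i) the exponent $3/4$ can be replaced by $1/2$.
\end{theorem}

No regularity is assumed in case (i). Its threshold has a natural order of magnitude: if $\Delta_r\Delta_c>N$, even regular margins cannot be realized. Case (ii) includes the typical degree sequences of dense random tables and graphs.

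A regular sequence of small density satisfies (i). One of density close to $1$ satisfies (i) after complementation, unless the complement is empty. The remaining ones satisfy (ii) for a suitable $A$. Hence:

\begin{corollary}\label{cor:regular}
Conclusions (a) and (b) hold for $d$-regular graphs, for every $d$. They also hold for regular margins of every density when $m/n$ is bounded above and below.
\end{corollary}

Fast exact generation has been studied mainly through switchings. McKay and Wormald~\cite{MWgen} handled maximum degree $O(N^{1/4})$, and Gao and Wormald~\cite{GW} handled regular graphs with $d=o(\sqrt n)$. Arman, Gao and Wormald~\cite{AGW} reduced the expected running times in these ranges to $O(N)$ and $O(nd+d^4)$ respectively. Theorem~\ref{thm:main} moves the first threshold to order $N^{1/2}$ and removes the second, with an overhead of $N^{o(1)}$.

Markov chain methods apply to all margins. They give randomized approximation schemes~\cite{JSV,BBV}, and the swap chain is now known to mix rapidly on all tables~\cite{FQW} and all graphs~\cite{OAI}. The latter work also gives an exact sampler. The running times are polynomials of high degree. We use that exact sampler only on instances of polylogarithmic size, or with very small probability.

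On the deterministic side, exact dynamic programming is polynomial when the sums on one side are bounded~\cite{MH}. Asymptotic formulas and expansions to any fixed order are known in several ranges~\cite{MWenum,BH,BR,IM}. Approximation schemes have recently been found for dense permanents~\cite{Yi} and for spin systems of unbounded degree~\cite{YZ}. We know of no earlier deterministic fully polynomial approximation scheme for either class in Theorem~\ref{thm:main}.

The proof rests on one observation. To make a random choice exactly, it is enough to compute its probability to $J$ bits in time $2^{o(J)}$ (up to polynomial factors), for \emph{every} $J$. This is the series method of simulation~\cite{Dev}. We obtain such algorithms from expansions whose terms are symmetric functions of the degrees. The number of terms up to order $J$ then grows like a number of partitions, which is subexponential.

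In case (i) the expansion converges. We prove this with Barvinok's interpolation method~\cite{Bar,PR}, a polymer argument of Koteck\'y--Preiss type~\cite{KP}, and a Gamma integral like the one Godsil and McKay used for Latin rectangles~\cite{GM}. In case (ii) we start from the Fourier integral of~\cite{MWenum,BH,IM} and control its expansion up to order proportional to $\nu$. Beyond that order a truncated form of the dynamic program of~\cite{MH} takes over.

The results have limits. We do not cover all margins. In particular the examples of~\cite{BSSV}, where $\Delta_r\Delta_c$ has order $N^2$, fall outside both classes. Whether (a) or (b) holds for all margins remains open. Our algorithm replaces the proposal of~\cite{CDHL}, so it gives no new guarantee for that proposal. We have not optimized constants and make no claim about practical speed.

Section~\ref{sec:prelim} collects three tools. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, first in case (i) and then in case (ii).

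\section{Preliminaries}\label{sec:prelim}

Time is measured on a random access machine with fair random bits. Polylogarithmic factors are absorbed by our bounds, and inputs of bounded size are handled by brute force. We write $(a)_k=a(a-1)\cdots(a-k+1)$. Positive constants $c,C$ may change from line to line, and in case (ii) they may depend on $A$.

The first tool is a slow sampler that works for every input.

\begin{lemma}[\cite{OAI}]\label{lem:fallback}
There is an algorithm that, for any realizable degree sequence on $\nu$ vertices, outputs an exactly uniform realization in expected time $\nu^{O(1)}$.
\end{lemma}

The statement in~\cite{OAI} is for graphs. For tables, add $m-1$ to every row sum. Comparing degree sums shows that in every graph realizing the new sequence the rows form a clique and the columns are independent. Deleting the clique gives a bijection with $\Omega$.

The second tool turns approximate probabilities into exact choices.

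\begin{lemma}\label{lem:lazy}
Consider a distribution on $k=O(N)$ outcomes. Suppose that for each $J\ge\log_2N$ its cumulative probabilities can be computed within $2^{-J}$ in time $N^{b}\exp(O(J^{3/4}))$. If they have already been computed within $N^{-b-3}$, then an exact sample costs $\log^{O(1)}N$ expected time.
\end{lemma}

\begin{proof}
Reveal the binary digits of a uniform number in $[0,1]$, and locate it among the cumulative probabilities by binary search. Start with $J_0=\lfloor(b+3)\log_2N\rfloor$ digits. While the answer is ambiguous, increase the precision by one digit and recompute. The probability that $J$ digits do not suffice is $O(k2^{-J})$. So recomputation has expected cost $\sum_{J\ge J_0}O(k2^{-J})N^b\exp(O(J^{3/4}))=o(1)$.
\end{proof}

The third tool bounds the size of our expansions.

\begin{lemma}\label{lem:monomials}
Let $s\in\{1,2\}$. If there are $O(k^{s-1})$ variables of weight $k$ for each $k\ge1$, then the number of monomials of weight at most $L$ is $\exp(O(L^{s/(s+1)}))$.
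\end{lemma}

\begin{proof}
For $0<x\le1$ the number is at most $e^{xL}\prod_k(1-e^{-xk})^{-O(k^{s-1})}=\exp(xL+O(x^{-s}))$. Take $x=L^{-1/(s+1)}$.
\end{proof}

So products, logarithms and exponentials of power series in such variables, truncated at weight $L$, take $\exp(O(L^{s/(s+1)}))$ arithmetic operations.

\section{Proof of Main Theorem}\label{sec:proof}

\subsection{Counting when $\Delta_r\Delta_c\le\eta N$}\label{sec:sparsecount}

We work in the configuration model, and allow one line to be partly filled. A \emph{state} consists of $d_v$ labeled points at each vertex $v$, $2M$ points in all, together with a vertex $v_0$ and a set $X$ of neighbors of $v_0$ in $H$. A \emph{pairing} splits the points into $M$ pairs. For tables, every pair must join a row to a column.

Loops, and the vertex pairs $\{v_0,w\}$ with $w\in X$, are \emph{forbidden}. A pairing is \emph{valid} if it joins no forbidden vertex pair and joins no vertex pair twice. Let $P$ be the fraction of valid pairings. When $X=\emptyset$,
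\begin{equation}\label{eq:config}
Z(\dd)=\frac{P}{\prod_vd_v!}\times
\begin{cases}M!&\text{for tables,}\\(2M-1)!!&\text{for graphs.}\end{cases}
\end{equation}

Let $\eta_0$ be a small absolute constant. A state is \emph{light} if there are upper bounds $\Delta_r,\Delta_c\ge1$ on its degrees (equal for graphs) such that $|X|$ is at most the bound that applies to $v_0$, and
\[
\Lambda:=\Delta_r\Delta_c\le\eta_0M .
\]
In a light state $M\ge1/\eta_0$. Moreover, for every vertex $v$ and every vertex $w$ that a pairing can join to $v$,
\begin{equation}\label{eq:light}
d_vd_w\le\Lambda,\qquad\sum_{w':\,\{v,w'\}\text{ forbidden}}d_{w'}\le2\Lambda .
\end{equation}

Put $\omega_e(k)=(-1)^k$ if the vertex pair $e$ is forbidden, and $\omega_e(k)=(-1)^k(1-k)$ otherwise. Then $\sum_k\binom jk\omega_e(k)$ is the indicator of $j=0$ in the first case and of $j\le1$ in the second. For a partial pairing $T$ with $k_e$ pairs joining $e$, put $\omega(T)=\prod_e\omega_e(k_e)$.

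A random pairing contains a given partial pairing of size $k$ with probability $\gamma^k/(a)_k$. Here $(a,\gamma)=(M,1)$ for tables and $(a,\gamma)=(M-\frac12,\frac12)$ for graphs. In both cases $\gamma/a\le1/M$. Define
\[
Q(t)=\sum_T\omega(T)t^{|T|},\qquad
P(z)=\sum_T\omega(T)\frac{(\gamma z)^{|T|}}{(a)_{|T|}} .
\]
Inclusion--exclusion gives $P=P(1)$, and the Gamma integral gives
\begin{equation}\label{eq:gamma}
P(z)=\frac1{\Gamma(a+1)}\int_0^\infty s^ae^{-s}Q(\gamma z/s)\,ds .
\end{equation}

\begin{lemma}\label{lem:Q}
In a light state, for $|t|\le8/M$, we have $Q(t)\ne0$ and $|\log Q(t)|=O(\eta_0M)$. Also $\sum_T|\omega(T)|(8/M)^{|T|}\le e^{O(\eta_0M)}$.
\end{lemma}

\begin{proof}
A \emph{bundle} $B$ is a nonempty partial pairing all of whose pairs join the same vertex pair $e$. Give it weight $w(B)=\omega_e(|B|)t^{|B|}$. Two bundles are \emph{compatible} if they use different vertex pairs and share no point. Then $Q(t)$ is the sum, over pairwise compatible families, of the product of the weights.

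Put $x_B=|w(B)|\exp(|B|)$, $u=|t|\exp(1)$ and $\xi=\Lambda u=O(\eta_0)$. Fix a point of $v$. At most $d_w\Lambda^{k-1}/(k-1)!$ bundles of size $k$ on $\{v,w\}$ contain it. By~\eqref{eq:light}, the sum of $x_B$ over all bundles containing this point is at most
\[
2Mu\,\xi e^{\xi}+2\Lambda u\,e^{\xi}=O(\eta_0).
\]
A fixed vertex pair carries at most $\Lambda^k/k!$ bundles of size $k$, so the sum of their $x_B$ is also $O(\eta_0)$. Hence $\sum_Bx_B=O(\eta_0M)$, which gives the last claim. For small $\eta_0$ we also get $x_B\le1/2$ and
\[
\sum_{B'\text{ incompatible with }B}x_{B'}\le|B|/2 .
\]

Let $Q_{\mathcal S}$ be the sum restricted to a set $\mathcal S$ of bundles. We show by induction on $|\mathcal S|$ that $|Q_{\mathcal S}/Q_{\mathcal S\setminus B}-1|\le x_B$ for all $B\in\mathcal S$. We have $Q_{\mathcal S}=Q_{\mathcal S\setminus B}+w(B)Q_{\mathcal S'}$, where $\mathcal S'$ consists of the members of $\mathcal S$ compatible with $B$. Remove the incompatible members from $\mathcal S\setminus B$ one at a time. The inductive hypothesis gives
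\[
|Q_{\mathcal S'}/Q_{\mathcal S\setminus B}|\le\prod_{B'}(1-x_{B'})^{-1}\le\exp(|B|),
\]
which completes the induction. Multiplying the ratios shows that $Q(t)\ne0$ and $|\log Q(t)|\le2\sum_Bx_B$.
\end{proof}

The integral~\eqref{eq:gamma} averages values of $Q$ whose phases differ by as much as a multiple of $M$. We show next that they never cancel.

\begin{lemma}\label{lem:P}
In a light state, $P(z)\ne0$ for $|z|\le2$.
\end{lemma}

\begin{proof}
First consider $s\le a/4$ in~\eqref{eq:gamma}. For $k\le M$ we have $|\gamma z/s|^k\le(8/M)^k(a/4s)^M$. Since $a-M\in\{0,-\frac12\}$, Lemma~\ref{lem:Q} bounds the contribution of this range by
\begin{equation}\label{eq:smalls}
e^{O(\eta_0a)}\,\frac{\sqrt\pi\,(a/4)^M}{\Gamma(a+1)}\le e^{O(\eta_0a)}\,O(\sqrt a)\,(e/4)^a .
\end{equation}

In the remaining range substitute $s=ax$. By Stirling's formula its contribution is
\[
(1+O(1/a))\sqrt{\frac a{2\pi}}\int_{1/4}^\infty e^{a\phi(x)}dx,\qquad
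\phi(x)=\log x-x+1+\frac1a\log Q\Big(\frac{\gamma z}{ax}\Big).
\]
The last term of $\phi$ is analytic and $O(\eta_0)$ for complex $|x|\ge1/4$. By Cauchy's estimates and Rouch\'e's theorem, $\phi'$ has a zero $x_0=1+O(\eta_0)$, and $\phi(x_0)=O(\eta_0)$.

Fix a small constant $\rho$, and take $\eta_0$ much smaller than $\rho^2$. Replace the interval $[1-\rho,1+\rho]$ by the polygonal path through $1-\rho$, $x_0-\rho$, $x_0+\rho$, $1+\rho$. For real $|y|\le\rho$,
\[
\phi(x_0+y)=\phi(x_0)-\tfrac12y^2(1+O(\rho)).
\]
The inequality $|e^w-1|\le|w|e^{|w|}$ shows that the middle segment contributes
\[
e^{a\phi(x_0)}\big(1+O(\rho)+O(1/a)+O(e^{-a\rho^2/2})\big).
\]
On the two short segments and the two real tails, $\mathrm{Re}\,\phi\le-\rho^2/4$. As $x\to\infty$ it decreases linearly. These parts therefore contribute $O(\sqrt a\,e^{-a\rho^2/5})$.

Now $|e^{a\phi(x_0)}|\ge e^{-O(\eta_0a)}$ and $a\ge1/\eta_0-1$. So for small $\eta_0$ the middle segment exceeds all other contributions together, including~\eqref{eq:smalls}.
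\end{proof}

Write $\log P(z)=\sum_{j\ge1}b_jz^j$. The polynomial $P$ has degree at most $M$ and constant term $1$. Factoring it and applying Lemma~\ref{lem:P} gives $|b_j|\le M2^{-j}$. Hence
\begin{equation}\label{eq:series}
\Big|\log P-\sum_{j\le L}b_j\Big|\le M2^{-L}.
\end{equation}

\begin{lemma}\label{lem:coeff}
Let $L\ge\log M$. The numbers $b_1,\dots,b_L$ can be computed in time $\nu\exp(O(\sqrt L))$. They can be updated in time $\exp(O(\sqrt L))$ when one vertex changes its degree, enters or leaves $X$, or starts or ceases to be $v_0$.
\end{lemma}

\begin{proof}
It suffices to compute $Q(t)$ up to degree $L$. Let $\mathcal L$ be the linear functional on polynomials in $(x_v)$ defined by $\mathcal L[\prod x_v^{\mu_v}]=\prod(d_v)_{\mu_v}$. Counting partial pairings with given multiplicities gives $Q(t)=\mathcal L[\Phi]$, where
\[
\Phi=\prod_{\{v,w\}\in E}(1+tx_vx_w)e^{-tx_vx_w}\prod_{w\in X}(1+tx_{v_0}x_w)^{-1}\prod_ve^{-tx_v^2/2}.
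\]
The last product is present only for graphs.

Split the vertices into at most four classes: $\{v_0\}$, $X$, and the remaining vertices on each side. Let $p_k$ be the $k$th power sum of the variables of a class, and give it weight $k$. The coefficient of $t^k$ in $\log\Phi$ is an explicit polynomial of weight $2k$ in these power sums. By Lemma~\ref{lem:monomials} we can expand $\Phi$ in them up to degree $L$ in $t$.

The functional $\mathcal L$ factors over the classes. On one class, its values on monomials in the $p_k$ are read off from
\[
\mathcal L\Big[\exp\sum_k\tau_kp_k\Big]=\prod_vG_{d_v}(\tau),\qquad
G_d(\tau)=\sum_{j_1,j_2,\ldots\ge0}(d)_{\sum kj_k}\prod_k\frac{\tau_k^{j_k}}{j_k!}.
\]
For each class, store $\sum_v\log G_{d_v}(\tau)$, truncated at weight $2L$. Each permitted change alters $O(1)$ summands. All numbers that occur are rationals with $L^{O(1)}$ bits.
\end{proof}

Taking $L=O(\log(N/\eps))$ in~\eqref{eq:series} and using~\eqref{eq:config} proves part (a) in case (i), for any $\eta\le\eta_0$.

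\subsection{Sampling when $\Delta_r\Delta_c\le\eta N$}

We generate a uniform valid pairing, one vertex at a time. By~\eqref{eq:config} this yields a uniform realization. The order of the vertices is specified below and does not affect exactness.

Before starting a vertex $v_0$, compute the current maxima $\Delta_r,\Delta_c$ and test whether $\Delta_r\Delta_c\le\eta_0M/2$. If the test fails, delete the vertices of degree zero and finish with Lemma~\ref{lem:fallback}. If it succeeds, set $X=\emptyset$. Every state met while completing $v_0$ is then light, because $M$ drops by at most $\Lambda$.

Take a point $p$ of $v_0$. Propose a uniform partner $q$ among its $M$ possible partners ($2M-1$ for graphs). If $q$ lies at $v_0$ or in $X$, put $\alpha_q=0$. Otherwise put $\alpha_q=P'/P$, where $P'$ belongs to the state obtained by deleting $p$ and $q$ and adding the vertex of $q$ to $X$. Accept $q$ with probability $\alpha_q/2$, and repeat until a proposal is accepted.

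The average of $\alpha_q$ is $1$. Also $\alpha_q$ is proportional to the probability that a uniform valid pairing contains $\{p,q\}$. So each trial succeeds with probability $1/2$, and the accepted partner has exactly the right distribution, provided that the following bound holds.

\begin{lemma}\label{lem:switch}
In a light state, $\alpha_q\le2$.
\end{lemma}

\begin{proof}
We use the standard switching. Take a valid pairing containing $\{p,q\}$, with $p$ at $v$ and $q$ at $w$. Choose a pair $(p',q')$ of the pairing, with $p'$ on the side of $p$ for tables and in either orientation for graphs. Replace the two pairs by $\{p,q'\}$ and $\{p',q\}$.

The result is valid unless the vertex of $q'$ is adjacent or forbidden to $v$, or the vertex of $p'$ is adjacent or forbidden to $w$. By~\eqref{eq:light} this excludes at most $6\Lambda$ choices. The result determines the original pairing. So $\{p,q\}$ has probability at most $1/(M-6\Lambda)$ for tables and at most $1/(2M-6\Lambda)$ for graphs. Multiply by the number of possible partners.
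\end{proof}

We maintain the data of Lemma~\ref{lem:coeff} with $L=C\log N$. By~\eqref{eq:series} and Lemma~\ref{lem:lazy}, each trial is carried out exactly in expected time $\exp(O(\sqrt{\log N}))$. There are $O(N)$ trials in expectation and $O(N)$ updates. It remains to choose the order so that the test rarely fails early.

Assume by symmetry that $\Delta_r\le\Delta_c$ in the input. Round these numbers up to powers of two, $D_r\le D_c$. Let $K$ be a large multiple of $\log N$. All vertices are alive at level $D_c$. In passing from level $D$ to level $D/2$, each living row survives with probability $1/2$. Each living column survives surely if $D>D_r$, and with probability $1/2$ otherwise. For graphs, every vertex survives with probability $1/2$. These choices are independent.

The vertices that do not survive are processed, in any order, before we move to the next level. We stop descending at the first level $D<2K$ and process the remaining vertices. Thus at level $D$ a row is alive with probability $\pi_r=D/D_c$, and a column with probability $\pi_c=\min(1,D/D_r)$.

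\begin{lemma}\label{lem:levels}
Let $\eta\le\eta_0/1024$. Except with probability $O(N\log N)e^{-K/8}$, the test can fail only when $M=O(K^2)$.
\end{lemma}

\begin{proof}
The sampler is exact for every order. So we may draw a uniform realization first, fix it, and regard the algorithm as revealing it. If $D_c<2K$ there is nothing to prove. Otherwise fix a level $D\ge K$.

By the Chernoff bound, except with probability $O(N)e^{-D/3}$, every column has at most $2D$ living neighbors and every row has at most $2\pi_cD_r$. The latter bound holds surely if $\pi_c=1$. Hence at level $D$ the product of the two maxima is at most
\begin{equation}\label{eq:upperlevel}
4\pi_r\pi_cD_rD_c\le16\,\pi_r\pi_c\,\eta N .
\end{equation}

Next we bound the number of living edges from below. For graphs, pass to a bipartite subgraph with $N'\ge N/2$ edges and call its sides rows and columns. For tables put $N'=N$. In both cases $D_rD_c\le N'/4$.

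Expose the columns first. The number $Y$ of edges with a living column is a sum of independent terms of size at most $D_c$. If $\pi_c=1$ then $Y=N'$. Otherwise its mean $\pi_cN'$ is at least $DD_c$. So $Y\ge\pi_cN'/2$, except with probability $e^{-D/8}$.

Now expose the rows. We may assume that each has at most $2\pi_cD_r$ living neighbors in the bipartite subgraph, an event that depends only on the columns. The number of living edges then has mean $\pi_rY\ge D\cdot2\pi_cD_r$. Except with probability $e^{-D/8}$ it is at least $\pi_rY/2\ge\pi_r\pi_cN/8$.

Between levels $D$ and $D/2$, the product of the maxima obeys~\eqref{eq:upperlevel}, while $M\ge\pi_r\pi_cN/32$ by the lower bound at level $D/2$. Their ratio is at most $512\eta\le\eta_0/2$, so the test succeeds. From the last level on, both maxima are $O(K)$. A union bound over the levels finishes the proof.
\end{proof}

With $K$ a large enough multiple of $\log N$, the expected cost of calling Lemma~\ref{lem:fallback} is polylogarithmic. This proves part (b) in case (i).

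\subsection{Counting balanced sequences}

In this subsection $\dd$ is an $(A,K)$-balanced integer sequence with $1\le K\le\nu^{1/10}$, and $\nu$ is large. Its sum is even for graphs, and its two sides have equal sums for tables. Our aim is the following lemma, which proves part (a) in case (ii).

\begin{lemma}\label{lem:dense}
For every $J\ge K+\log\nu$, the number $\log Z(\dd)$ can be computed within $2^{-J}$ in time $\nu\exp(O(J^{3/4}))$.
\end{lemma}

For a vector $\theta$ indexed by the vertices and an edge $e=\{v,w\}$, write $\theta_e=\theta_v+\theta_w$. A \emph{side} of $K_n$ means the whole vertex set. For tables let $g$ be $+1$ on rows and $-1$ on columns, and for graphs let $g=0$. Put
\[
\mathcal Q(\theta)=\sum_{e\in E}\theta_e^2+\tfrac12(g\cdot\theta)^2=\sum_vh'_v\theta_v^2+\tau\Big(\sum_v\theta_v\Big)^2 .
\]
Here $(h'_v,\tau)=(h_v,\frac12)$ for tables and $(h'_v,\tau)=(n-2,1)$ for graphs. The matrix of $\mathcal Q$ is diagonal plus rank one, and its inverse has $\ell_\infty$ operator norm $O(1/\nu)$.

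Let $\sigma^2=\lambda(1-\lambda)$ and
\[
F(u)=\log(1-\lambda+\lambda e^u)-\lambda u=\tfrac12\sigma^2u^2+\sum_{k\ge3}F_ku^k .
\]
This function is analytic and bounded for $|u|\le1$, so $F_k=O(1)$.

\paragraph{The saddle point.}
Let $\delta$ be a real vector with $g\cdot\delta=0$ and $\|\delta\|_\infty=O(\sqrt{K\nu})$. The map
\[
\beta\longmapsto\sigma^{-2}\mathcal Q^{-1}\Big(\delta_v-\sum_{e\ni v}\big(F'(\beta_e)-\sigma^2\beta_e\big)\Big)_v
\]
is a contraction of the ball $\|\beta\|_\infty\le C\sqrt{K/\nu}$, with Lipschitz constant $o(1)$. Taking the inner product of the fixed point equation with $g$ gives $g\cdot\beta=0$. Therefore the fixed point is the unique solution in the ball of
\begin{equation}\label{eq:saddle}
\sum_{e\ni v}F'(\beta_e)=\delta_v\quad\text{for all }v,\qquad g\cdot\beta=0 .
\end{equation}
It depends on $\delta$ with $\ell_\infty$ Lipschitz constant $O(1/\nu)$. By expanding $F'$ and using power sums of $\beta$, we can compute it to $L\ge\log\nu$ bits in time $\nu L^{O(1)}$.

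Take $\delta_v=d_v-\lambda h_v$. Summing~\eqref{eq:saddle} over $v$ gives $\sum_eF'(\beta_e)=0$, and so $\sum_e\beta_e=O(\sum_e\beta_e^2)=O(\nu K)$. Together with $g\cdot\beta=0$, this yields
\begin{equation}\label{eq:betasum}
\sum_v\beta_v^2=O(K),\qquad\sum_{v\in\text{a side}}\beta_v=O(K).
\end{equation}

Include each edge $e$ independently with probability $p_e=\lambda+F'(\beta_e)$. The expected degrees are $\dd$. The log-odds of $p_e$ are $\beta_e$ plus a constant, so all realizations of $\dd$ have the same probability $e^{-\mathcal H}$, where $\mathcal H$ is the entropy of this random graph. Hence $Z(\dd)=e^{\mathcal H}\Pi$, where
\[
\Pi=\Prob(\text{degrees}=\dd)=(2\pi)^{-\nu}\int_{(\mathbb R/2\pi\mathbb Z)^\nu}f(\theta)\,d\theta,\qquad
f(\theta)=\prod_e(1-p_e+p_ee^{i\theta_e})e^{-ip_e\theta_e}.
\]
The function $f$ has the following \emph{symmetries}: $\theta\mapsto\theta+\pi\one$ for graphs, and $\theta\mapsto\theta+sg$ for tables.

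Put $q(\theta)=\frac12\sum_ep_e(1-p_e)\theta_e^2$. Define the Gaussian term by
\[
\mathcal G(p)=2(2\pi)^{-\nu}\int_{\mathbb R^\nu}e^{-q}\quad\text{(graphs)},\qquad
\mathcal G(p)=(2\pi)^{1-\nu}\int_{\theta_{w_0}=0}e^{-q}\quad\text{(tables)},
\]
where $w_0$ is any vertex. We use the following consequence of the asymptotic formulas of Barvinok and Hartigan~\cite{BH}, whose correction factor is bounded above and below. If the maximum entropy probabilities $p_e$ are bounded away from $0$ and $1$, the two sides of a bipartite host have comparable sizes, and $\nu$ is large, then
\begin{equation}\label{eq:BH}
c\,\mathcal G(p)\le\Pi\le C\,\mathcal G(p).
\end{equation}

Set $\kappa=2$ for graphs and $\kappa=\sqrt\pi\,\sigma\nu$ for tables. Integrating along $g$ shows that in both cases
\[
\mathcal G(p)=\kappa(2\pi)^{-\nu}\int_{\mathbb R^\nu}e^{-q-\sigma^2(g\cdot\theta)^2/4}\,d\theta .
\]
Let $\mathcal G_0$ be the value of this expression when every $p_e$ equals $\lambda$. It is explicit, and at least $\nu^{-C\nu}$.

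From now on $\E$ refers to the Gaussian density proportional to $e^{-\sigma^2\mathcal Q/2}$. The number $\E\theta_e^2$ is the same for all edges, and $\sum_ep_e(1-p_e)\le|E|\sigma^2$ by concavity. So Jensen's inequality gives $\mathcal G(p)\ge\mathcal G_0$, and hence
\begin{equation}\label{eq:lower}
\Pi\ge c\,\mathcal G_0 .
\end{equation}

\paragraph{The main region.}
Let $B=[-\rho,\rho]^\nu$ for a small constant $\rho$, and put
\[
R_z(\theta)=\sum_{k\ge3}z^{k-2}F_k\sum_e\big[(\beta_e+i\theta_e)^k-\beta_e^k-ik\theta_e\beta_e^{k-1}\big].
\]
On $B$ we have $f(\theta)e^{-\sigma^2(g\cdot\theta)^2/4}=e^{R_1(\theta)-\sigma^2\mathcal Q(\theta)/2}$.

\begin{lemma}\label{lem:moment}
For $|z|\le2$, we have $\E[\one_Be^{2\,\mathrm{Re}\,R_z}]\le e^{O(K)}$.
\end{lemma}

\begin{proof}
On $B$, the terms with $k\ge4$ total
\[
O\Big(\sum_e\theta_e^2(\theta_e^2+\beta_e^2)\Big)=O\Big(\nu\sum_v\theta_v^4+K\sum_v\theta_v^2\Big).
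\]
The term with $k=3$ is a bounded linear combination of
\begin{align*}
\sum_e\theta_e^3&=\sum_v\Big(h_v\theta_v^3+3\theta_v^2\sum_{w\sim v}\theta_w\Big),\\
\sum_e\beta_e\theta_e^2&=\sum_v\Big(h_v\beta_v\theta_v^2+\theta_v^2\sum_{w\sim v}\beta_w+2\beta_v\theta_v\sum_{w\sim v}\theta_w\Big).
\end{align*}
A sum over $w\sim v$ is a sum over a side, with the term $w=v$ removed for graphs.

Let $T^2$ be the sum of the squares of the side sums of $\theta$, and fix a small constant $b>0$. Apply~\eqref{eq:betasum}, the Cauchy--Schwarz inequality, and $|xy|\le b'x^2+y^2/b'$ with $b'$ a small multiple of $b$. This gives
\[
2\,\mathrm{Re}\,R_z\le bT^2+\sum_vY_v,\qquad
Y_v=c_1\nu\theta_v^3+c_2\nu\beta_v\theta_v^2+C\nu\theta_v^4+CK\theta_v^2 .
\]
The real numbers $c_1,c_2$ are $O(1)$ and depend only on $z$ and on the side of $v$.

Our Gaussian density is at most a constant times the density of independent variables $N(0,1/(\sigma^2h'_v))$. Under the latter, $e^{2bT^2}$ has bounded mean if $b$ is small. For small $\rho$ and $|\theta_v|\le\rho$, the quantity $|Y_v|$ is at most a small multiple of $\nu\theta_v^2$. Use $e^y\le1+y+y^2e^{|y|}$, and note that $\theta_v^3$ has mean zero on $[-\rho,\rho]$. The mean of $\one_{|\theta_v|\le\rho}e^{2Y_v}$ is then at most $1+c_3\beta_v+O(K/\nu)$, where $c_3=O(1)$ is constant on each side. By~\eqref{eq:betasum}, the product over $v$ is at most $e^{O(K)}$. The Cauchy--Schwarz inequality completes the proof.
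\end{proof}

\begin{lemma}\label{lem:local}
$\Pi/\mathcal G_0=\E[\one_Be^{R_1}]+O(e^{-c\nu})$.
\end{lemma}

\begin{proof}
Let $B'=[-\rho/4,\rho/4]^\nu$, and let $\mathcal O$ be the union of its images under the symmetries. We first show that
\begin{equation}\label{eq:fold}
\int_{\mathcal O^c}|f|\le e^{-c\nu}\int_{B'}|f|+e^{-c\nu^2}.
\end{equation}
Write $\|x\|$ for the distance from $x$ to $2\pi\mathbb Z$. The factor of $|f|$ at an edge $e$ is at most $e^{-c\|\theta_e\|^2}$. It is at least $e^{-C\theta_e^2}$ when $|\theta_e|\le1$.

Fix a constant $\xi>0$ much smaller than $\rho^2$. The points with $\sum_e\|\theta_e\|^2>\xi\nu^2$ contribute at most $e^{-c\nu^2}$. Every other point is mapped into
\[
\mathcal D=\Big\{\theta:\sum_v\|\theta_v\|^2\le C\xi\nu\Big\}
\]
by one of a bounded number of symmetries. To see this, choose a vertex $w$ (a column, for tables) with $\sum_{v\sim w}\|\theta_v+\theta_w\|^2\le C\xi\nu$. For graphs, averaging over the edges gives $\|2\theta_w\|^2\le C\xi$, so $\theta_w$ is close to $0$ or $\pi$. For tables, shift by a multiple of $\sqrt\xi\,g$ to make $\|\theta_w\|\le\sqrt\xi$. This controls the rows, and averaging over the rows then controls the columns.

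Let $\theta\in\mathcal D\setminus B'$, and put $S=\{v:\|\theta_v\|>\rho/4\}$. All but $O(\xi\nu/\rho^2)$ vertices have $\|\theta_w\|\le\rho/8$. So the edges meeting $S$ contribute at most $e^{-c\rho^2\nu|S|}$ to $|f(\theta)|$. Replace the coordinates in $S$ by arbitrary values in $[-\sqrt\xi,\sqrt\xi]$. The new point $\theta'$ lies in $B'$, and the same edges now contribute at least $e^{-C\xi\nu|S|}$. Thus $|f(\theta)|\le e^{-c\nu|S|}|f(\theta')|$. Integrating, the points with a given $S$ contribute at most $(\pi e^{-c\nu}/\sqrt\xi)^{|S|}\int_{B'}|f|$. Summing over nonempty $S$ proves~\eqref{eq:fold}.

For graphs, let $W$ be the indicator of $B\cup(B+\pi\one)$. For tables, with coordinates reduced to $(-\pi,\pi]$, let
\[
W(\theta)=\frac{\kappa}{2\pi}\int_0^{2\pi}\one_B(\theta+sg)\,e^{-\sigma^2(g\cdot(\theta+sg))^2/4}\,ds .
\]
This is a truncated Gaussian integral in $s$, of width $O(1/\nu)$. In both cases $0\le W\le1$ everywhere, and $W\ge1-e^{-c\nu}$ on $\mathcal O$. By the symmetries and Lemma~\ref{lem:moment},
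\[
(2\pi)^{-\nu}\int fW=\mathcal G_0\,\E[\one_Be^{R_1}],\qquad
(2\pi)^{-\nu}\int|f|W\le e^{O(K)}\mathcal G_0 .
\]
Finally,~\eqref{eq:fold} gives $\int|f|(1-W)\le e^{-c\nu}\int|f|W+e^{-c\nu^2}$. The lemma follows because $K\le\nu^{1/10}$ and $\mathcal G_0\ge\nu^{-C\nu}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
Let $c_0$ be a small constant.

\medskip\noindent\emph{Case 1: $J\le c_0\nu$.}
Write $e^{R_z(\theta)}=\sum_jr_j(\theta)z^j$. Each $r_j$ is a polynomial of degree at most $3j$. Cauchy's formula on $|z|=2$ and Lemma~\ref{lem:moment} give $\|\one_Br_j\|_2\le e^{O(K)}2^{-j}$.

The complement of $B$ has Gaussian probability at most $e^{-c\nu}$. Gaussian hypercontractivity~\cite{Jan} states that $\|r\|_4\le3^{D/2}\|r\|_2$ for a polynomial $r$ of degree $D$. Hence, for $j$ at most a small multiple of $\nu$,
\[
\|\one_{B^c}r_j\|_2\le e^{-c\nu/4}\,3^{3j/2}\|r_j\|_2\le e^{-c\nu/8}\|r_j\|_2 .
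\]
In particular $\|r_j\|_2\le2\|\one_Br_j\|_2$. With Lemma~\ref{lem:local} we obtain, for $L$ at most a small multiple of $\nu$,
\[
\Pi/\mathcal G_0=\sum_{j\le L}\E r_j+O\big(e^{O(K)}2^{-L}+e^{-c\nu}\big).
\]
By~\eqref{eq:lower}, taking $L=CJ$ gives relative error at most $2^{-J-2}$, provided $c_0$ is small.

To evaluate the sum, define $S_{a,b}=\sum_v\beta_v^a\theta_v^b$ on each side, and give it weight $a+b$. The coefficient of $z^{k-2}$ in $R_z$ is an explicit quadratic polynomial of weight $k$ in these sums. So $r_j$ is a polynomial in them of weight at most $3j$.

Let $\xi_v$ be independent $N(0,1/(\sigma^2h'_v))$ variables, and put $s=\sum_v1/h'_v$ and $\zeta=(1-(1+\tau s)^{-1/2})/s$. Comparing covariances shows that we may take
\[
\theta_v=\xi_v-\frac{\zeta}{h'_v}\sum_w\xi_w .
\]
The shift is constant on each side. Substituting it expresses $r_j$ through the corresponding sums $S_{a,b}(\xi)$, with the same weights. The joint moments of these sums are read off from the formal power series
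\[
\prod_v\E\exp\Big(\sum_{a,b}t_{a,b}\,\beta_v^a\xi_v^b\Big),
\]
with one set of variables $t_{a,b}$ for each side. By Lemma~\ref{lem:monomials} this takes $\nu\exp(O(L^{2/3}))$ operations. Working with $L^{O(1)}$ bits is enough. The entropy $\mathcal H$ is computed from power sums of $\beta$ in time $\nu L^{O(1)}$.

\medskip\noindent\emph{Case 2: $J>c_0\nu$.}
Let $Y=C\nu(J+\nu^{1.1})=O(J^{2.1})$. Call a degree sequence $(d'_v)_{v\in U}$ on a vertex set $U$ \emph{admissible} if
\[
\sum_{v\in U}\big(d'_v-\lambda\deg_{H[U]}v\big)^2\le Y .
\]
We claim that in all but a fraction $2^{-J-2}$ of the realizations of $\dd$, every induced subgraph has an admissible degree sequence.

Include the edges of $H$ independently with probability $\lambda$. For fixed $U$, let $x$ be the vector of the deviations above. Hoeffding's inequality gives $\Prob(u\cdot x\ge t)\le e^{-t^2/\nu}$ for each unit vector $u$. A $\frac12$-net of the unit sphere and a union bound over $U$ show that the bad event has probability at most $10^\nu e^{-Y/(4\nu)}$. In this model the degrees equal $\dd$ with probability
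\[
\Pi\exp\Big(-\sum_e\mathrm{KL}(p_e\|\lambda)\Big)\ge\nu^{-C\nu}e^{-O(\nu K)}\ge e^{-O(\nu^{1.1})},
\]
by~\eqref{eq:lower}. Conditioning on this event gives the uniform distribution and proves the claim.

Now count realizations by repeatedly deleting a vertex of largest degree, with ties between the sides resolved in favor of rows. Record only the multiset of degrees on each side, and discard inadmissible sequences. Two successive histograms determine how many neighbors of each degree the deleted vertex had. So each transition has a product of binomial coefficients as its weight. By the claim, the resulting count lies between $(1-2^{-J-2})Z(\dd)$ and $Z(\dd)$.

In an admissible sequence at most $Y^{1/3}$ deviations exceed $Y^{1/3}$ in absolute value. The others take $O(Y^{1/3})$ distinct values. There are therefore $\exp(O(Y^{1/3}\log\nu))\le\exp(O(J^{3/4}))$ states, and they can be listed within this time.
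\end{proof}

\subsection{Sampling balanced sequences}

Here we draw a whole line at once. Keep the notation of the previous subsection and fix a vertex $v$. For a set $S$ of $d_v$ neighbors of $v$ in $H$, let $\dd^S$ be the residual sequence on $H-v$. For any set $S$ of neighbors, let $\mu(S)$ be its probability when each $w$ is included independently with probability $p_{vw}$.

\begin{lemma}\label{lem:ratio}
There is a constant $C_1$ such that $Z(\dd^S)/Z(\dd)\le C_1\sqrt\nu\,\mu(S)$ whenever $|S|=d_v$.
\end{lemma}

\begin{proof}
Let $p^-$ be the restriction of $p$ to $H-v$. Then
\[
\frac{Z(\dd^S)}{Z(\dd)}=\mu(S)\,\frac{\Prob_{p^-}(\text{degrees}=\dd^S)}{\Pi}.
\]
Let $p'$ be the maximum entropy probabilities for $\dd^S$. Every realization of $\dd^S$ has probability $\prod_e(p^-_e)^{p'_e}(1-p^-_e)^{1-p'_e}$ under $p^-$. By Gibbs' inequality this is at most its probability under $p'$. So~\eqref{eq:BH} bounds the fraction on the right by $C\,\mathcal G(p')/\mathcal G(p)$.

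The expected degrees under $p^-$ differ from $\dd^S$ by at most $1$ in each coordinate. Apply the Lipschitz bound for~\eqref{eq:saddle} on $H-v$, with the same $\lambda$. For tables, first shift the restriction of $\beta$ along $g$, which does not change $p^-$. This gives $|p'_e-p^-_e|=O(1/\nu)$. The two quadratic forms therefore agree within a factor $1+O(1/\nu)$, and so $\mathcal G(p')\le C\,\mathcal G(p^-)$.

Finally, in the integral defining $\mathcal G(p)$, choose $w_0\ne v$ and restrict to $|\theta_v|\le\nu^{-1/2}$. The edges at $v$ then contribute at least $c\exp(-C\sum_{w\ne v}\theta_w^2)$. Under the Gaussian measure that defines $\mathcal G(p^-)$, each $\theta_w$ has variance $O(1/\nu)$. Jensen's inequality gives $\mathcal G(p)\ge c\,\nu^{-1/2}\mathcal G(p^-)$.
\end{proof}

To draw the neighborhood of $v$, propose $S$ from $\mu$. Reject it if $|S|\ne d_v$, and otherwise accept it with probability
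\[
\frac{Z(\dd^S)}{C_1\sqrt\nu\,\mu(S)\,Z(\dd)} .
\]
Each trial succeeds with probability exactly $1/(C_1\sqrt\nu)$. The accepted set has exactly the right distribution.

The probability $p_{vw}$ depends on $w$ only through $d_w$, so the neighbors fall into $O(\sqrt{K\nu})$ classes. Tabulate the binomial distribution of each class once. In each trial, draw only the class counts, using Lemma~\ref{lem:lazy}. Choose the actual subsets only if the counts sum to $d_v$. This happens with probability $O(\nu^{-1/2})$, because $|S|$ is a sum of independent indicators with variance of order $\nu$. So in expectation there are $O(\sqrt\nu)$ trials, and $O(1)$ of them need Lemma~\ref{lem:dense}. For $K=O(\log N)$, one vertex is therefore processed exactly in expected time $\nu\exp(O(\log^{3/4}N))$, where $N$ refers to the original input.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b) in case (ii)]
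Let $K$ be a large multiple of $\log N$, and process the vertices in uniformly random order. Before each step, test whether the residual sequence is $(2A,K)$-balanced and has at least $(4K)^{11}$ vertices. If so, use the step just described. Every sequence $\dd^S$ that can arise is $(3A,4K)$-balanced, so the lemmas apply. If the test fails, finish with Lemma~\ref{lem:fallback}. The output is exactly uniform.

As before, we may fix the realization and use only the randomness of the order. The last $u\ge(4K)^{11}$ vertices form a uniform subset $U$. For each vertex $v$, consider
\[
\sum_{w\in U,\ w\sim v}\big(\one[vw\text{ is an edge}]-\lambda\big).
\]
Its mean is $(u/\nu)(d_v-\lambda h_v)$, which is at most $\sqrt{Au\log\nu}$ in absolute value. By Hoeffding's inequality for sampling without replacement, the sum is at most $\sqrt{Ku}/(4A)$ in absolute value, except with probability $2e^{-cK}$. Likewise each side retains at least $u/(2A)$ vertices, except with probability $e^{-cu}$.

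When these bounds hold for all $v$, the residual density differs from $\lambda$ by at most $\frac12\sqrt{K/u}$. The residual sequence is then $(2A,K)$-balanced. A union bound over $u$ and $v$ shows that the test fails with $u\ge(4K)^{11}$ only with probability $O(\nu^2e^{-cK})$. So the expected cost of calling Lemma~\ref{lem:fallback} is polylogarithmic.

There are at most $\nu$ other steps, and $N$ has order $\nu^2$. The total expected time is $N\exp(O(\log^{3/4}N))$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGW} A.~Arman, P.~Gao, and N.~Wormald. Fast uniform generation of random graphs with given degree sequences. \emph{Random Structures and Algorithms}, 59, 2021.

\bibitem{Bar} A.~Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.

\bibitem{BH} A.~Barvinok and J.~A. Hartigan. The number of graphs and a random graph with a given degree sequence. \emph{Random Structures and Algorithms}, 42, 2013. arXiv:1003.0356.

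\bibitem{BKS} M.~Bayati, J.~H. Kim, and A.~Saberi. A sequential algorithm for generating random graphs. \emph{Algorithmica}, 58, 2010.

\bibitem{BBV} I.~Bez\'akov\'a, N.~Bhatnagar, and E.~Vigoda. Sampling binary contingency tables with a greedy start. \emph{Random Structures and Algorithms}, 30, 2007.

\bibitem{BSSV} I.~Bez\'akov\'a, A.~Sinclair, D.~\v{S}tefankovi\v{c}, and E.~Vigoda. Negative examples for sequential importance sampling of binary contingency tables. arXiv:math/0606650.

\bibitem{Bla} J.~Blanchet. Efficient importance sampling for binary contingency tables. \emph{Annals of Applied Probability}, 19, 2009.

\bibitem{BD} J.~Blitzstein and P.~Diaconis. A sequential importance sampling algorithm for generating random graphs with prescribed degrees. \emph{Internet Mathematics}, 6, 2010.

\bibitem{BR} D.~Burstein and J.~Rubin. Degree switching and partitioning for enumerating graphs to arbitrary orders of accuracy. arXiv:1511.03738.

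\bibitem{CDHL} Y.~Chen, P.~Diaconis, S.~Holmes, and J.~S. Liu. Sequential Monte Carlo methods for statistical analysis of tables. \emph{Journal of the American Statistical Association}, 100, 2005.

\bibitem{Dev} L.~Devroye. \emph{Non-Uniform Random Variate Generation}. Springer, 1986.

\bibitem{FQW} W.~Fu, Q.~Qin, and G.~Wang. Spectral gap for the binary fixed-margin swap chain. arXiv:2606.22636.

\bibitem{GW} P.~Gao and N.~Wormald. Uniform generation of random regular graphs. \emph{SIAM Journal on Computing}, 46, 2017.

\bibitem{GM} C.~D. Godsil and B.~D. McKay. Asymptotic enumeration of Latin rectangles. \emph{Journal of Combinatorial Theory, Series B}, 48, 1990.

\bibitem{IM} M.~Isaev and B.~D. McKay. Asymptotic enumeration of graph factors by cumulant expansion. arXiv:2508.18731.

\bibitem{Jan} S.~Janson. \emph{Gaussian Hilbert Spaces}, Chapter 5. Cambridge University Press, 1997.

\bibitem{JSV} M.~Jerrum, A.~Sinclair, and E.~Vigoda. A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries. \emph{Journal of the ACM}, 51, 2004.

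\bibitem{KP} R.~Koteck\'y and D.~Preiss. Cluster expansion for abstract polymer models. \emph{Communications in Mathematical Physics}, 103, 1986.

\bibitem{MWenum} B.~D. McKay and N.~C. Wormald. Asymptotic enumeration by degree sequence of graphs of high degree. \emph{European Journal of Combinatorics}, 11, 1990.

\bibitem{MWgen} B.~D. McKay and N.~C. Wormald. Uniform generation of random regular graphs of moderate degree. \emph{Journal of Algorithms}, 11, 1990.

\bibitem{MH} J.~W. Miller and M.~T. Harrison. Exact sampling and counting for fixed-margin matrices. \emph{Annals of Statistics}, 41, 2013.

\bibitem{OAI} OpenAI. Polynomial mixing of the switch chain for every graphical degree sequence. Preprint, September 2026, github.com/openai/math.

\bibitem{PR} V.~Patel and G.~Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. \emph{SIAM Journal on Computing}, 46, 2017.

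\bibitem{Yi} Z.~Yi. Diffuse Gaussian truncation for deterministic approximate counting. arXiv:2609.04079.

\bibitem{YZ} Y.~Yin and X.~Zhang. Deterministic approximate counting beyond bounded degree. arXiv:2611.41741.
\end{thebibliography}
\end{document}
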